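\documentclass[reqno,11pt,a4paper]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{conj}{Conjecture}
\numberwithin{equation}{section}

\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}
\renewcommand{\H}{\mathbb H}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\CC}{\mathcal C}
\newcommand{\DD}{\mathcal D}
\newcommand{\EE}{\mathcal E}
\newcommand{\GG}{\mathcal G}
\newcommand{\PP}{\mathcal P}
\newcommand{\TT}{\mathcal T}
\newcommand{\VV}{\mathcal V}
\newcommand{\eps}{\varepsilon}
\newcommand{\tn}{\widetilde n}
\newcommand{\sep}{\operatorname{sep}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\begin{document}

\title{Triple correlation of hyperbolic lattice distances}
\author{Claude}
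\date{Autonomous unpublished manuscript}

\begin{abstract}
Consider the orbit of a point $w$ of the hyperbolic plane under a lattice $\Gamma$ in $\mathrm{PSL}_2(\R)$, ordered by distance from an observer $z$. We study these distances at the scale of their mean spacing. For every $\Gamma$, arithmetic or not, we prove that the pair correlation is Poissonian for all $w$ and almost all $z$, and that the triple correlation is Poissonian for almost all pairs $(z,w)$.
\end{abstract}

\maketitle

\section{Introduction}\label{sec1}

The correlation functions of a sequence record how often several of its terms fall within a few mean spacings of one another. Many deterministic sequences are expected to have the correlations of a Poisson process. The best known prediction of this kind is that of Berry and Tabor \cite{BT} for the energy levels of integrable systems. Proofs are scarce, and in planar lattice point problems they seldom go past the pair correlation.

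The Euclidean model is the sequence of squared lengths of the vectors of a planar lattice, which is the spectrum of a flat torus. Sarnak \cite{Sar} proved that its pair correlation is Poissonian for almost every lattice, and Eskin, Margulis and Mozes \cite{EMM} replaced ``almost every'' by a Diophantine condition. For tori of higher dimension see \cite{Van,KMW}. In the plane, Aistleitner, Blomer and Radziwi\l\l\ \cite{ABR} showed that the triple correlation is Poissonian after averaging over the lattice.

For the orbit of a lattice $\Gamma\subseteq\mathrm{PSL}_2(\R)$ in the hyperbolic plane $\H$, one of the two polar coordinates is well understood. Following \cite{BPPZ}, Boca, Popa and Zaharescu \cite{BPZ} conjectured a formula for the pair correlation of the angles, and proved it at the elliptic points of the modular group. Kelmer and Kontorovich \cite{KK} proved the conjecture, Risager and S\"odergren \cite{RS} treated higher dimensions, and Marklof and Vinogradov \cite{MV} found all the local statistics of the angles. These are not Poissonian, and they depend on $\Gamma$.

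Our subject is the other coordinate, the distance. Differences of lengths of geodesics were studied by Pollicott and Sharp \cite{PS} and by Parkkonen and Paulin \cite{PP}, at scales much coarser than the mean spacing. Lattice point counting cannot reach that spacing either. Even the square root error term, proved for almost all centres by Chatzakos and Dimakis \cite{CD}, only controls annuli which hold about $X^{1/2}$ or more of the first $X$ points. We know of no earlier result on the correlations of the distances at the scale of the mean spacing.

Let $V_\Gamma$ be the area of $\Gamma\backslash\H$, let $z,w\in\H$, and let $e_w$ be the order of the stabilizer of $w$. We arrange the numbers
\[
\frac{2\pi}{e_wV_\Gamma}\big(\cosh d(z,p)-1\big),\qquad p\in\Gamma w,
\]
in a sequence $\lambda_1\le\lambda_2\le\cdots$. The normalization gives $\lambda_j\sim j$. For $f\in C_c(\R^{k-1})$ put
\[
R_k(f,X)=\frac1X\sum_{\substack{j_1,\ldots,j_k\ \mathrm{distinct}\\ \lambda_{j_1}\le X}}
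f(\lambda_{j_2}-\lambda_{j_1},\ldots,\lambda_{j_k}-\lambda_{j_1}).
\]
The $k$-level correlation is \emph{Poissonian} if $R_k(f,X)\to\int f$ as $X\to\infty$, for every such $f$. The analogue of the Berry--Tabor prediction is the following.

\begin{conj}\label{Conj1}
For every lattice $\Gamma$ and almost every $(z,w)$, the $k$-level correlation of $(\lambda_j)$ is Poissonian for all $k\ge2$.
\end{conj}

We prove the first two cases.

\begin{theorem}\label{Thm1}
Let $\Gamma$ be any discrete subgroup of $\mathrm{PSL}_2(\R)$ of finite covolume.

{\em (i)} For every $w\in\H$, the pair correlation of $(\lambda_j)$ is Poissonian for all $z\in\H$ outside a set of Hausdorff dimension less than $2$.

{\em (ii)} The triple correlation of $(\lambda_j)$ is Poissonian for all $(z,w)\in\H\times\H$ outside a set of Hausdorff dimension less than $4$.
\end{theorem}

Part (i) is the hyperbolic counterpart of Sarnak's theorem. Part (ii), our main result, concerns individual sequences and involves no averaging over parameters. Together they determine the frequency of small gaps to first order, in agreement with the exponential law $1-e^{-s}$.

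\begin{corollary}\label{Cor1}
For almost every $(z,w)$ and every $s>0$, all limit points of
$\frac1N\#\{j\le N:\lambda_{j+1}-\lambda_j\le s\}$ as $N\to\infty$ lie in $[s-\frac{s^2}{2},s]$.
\end{corollary}

Some centres must be excluded. For instance, if $\Gamma=\mathrm{PSL}_2(\Z)$ and $z=w=i$, then $2\cosh d(z,p)$ is always an integer.

A general $\Gamma$ offers no Diophantine equations to count, so the proof is geometric. We outline it for the points at distance $\log T+O(1)$, where the mean spacing is about $1/T$.

\emph{Step 1.} Two distances nearly agree when $z$ is near the bisector of two orbit points. In Section \ref{sec3} we show that few pairs of orbit points share a bisector, by composing the corresponding reflections. This proves part (i). It also shows that the directions of close pairs are spread out, for most $(z,w)$. The quantity we bound is a discretized form of the bisector energy of Lund, Sheffer and de Zeeuw \cite{LSZ}, and the passage to rigid motions is in the spirit of Elekes and Sharir \cite{ES}.

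\emph{Step 2.} In Section \ref{sec4} we bound the fourth moment of the number of orbit points in an annulus of width $1/T$, using the square function estimate of Guth, Wang and Zhang \cite{GWZ} once in $z$ and once in $w$. This allows us to discard triples which lie in rare annuli.

\emph{Step 3.} The centres $(z,w)$ for which three given distances agree form a surface in $\H\times\H$. The variance of the triple correlation is a sum over pairs of such surfaces, and transversal pairs contribute little to it (Section \ref{sec7}). The same principle underlies the invariance theorems for stationary processes of flats; see Kallenberg \cite{Kal}. The real task is to bound the pairs which are not transversal.

\emph{Step 4.} In Section \ref{sec5} we show that for spread out directions, almost all failures of transversality are folds, that is, the two surfaces separate quadratically.

\emph{Step 5.} A fold at scale $1/T$ remains visible at every coarser scale. We need to count folds at a scale slightly finer than $T^{-1/2}$. This is done in Section \ref{sec6}, by splitting into high and low frequencies as in the incidence estimates of Guth, Solomon and Wang \cite{GSW}.

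Conjecture \ref{Conj1} remains open for $k\ge4$, where the variance involves at least six equations in the four coordinates of $(z,w)$. In particular we do not determine the full gap distribution. The method also gives no explicit pair of centres, and no information on the diagonal $z=w$.

\section{Preliminary computations}\label{sec2}

We identify $\H$ with the upper sheet of $\ip ZZ=1$ in $\R^3$, where $\ip ZW=Z_0W_0-Z_1W_1-Z_2W_2$. Then $\cosh d(z,w)=\ip zw$. Fix a product $U\subseteq\H\times\H$ of two closed discs, with centre $x_0=(z_0,w_0)$, and a large constant $C_*$. For $x=(z,w)$ and $T$ large, let
\[
\ell_\gamma(x)=d(z,\gamma w),\qquad
\Gamma_T=\{\gamma\in\Gamma:|\ell_\gamma(x_0)-\log T|\le C_*\},\qquad
\varrho(r)=\frac{\pi e^r}{V_\Gamma}.
\]
Implied constants may depend on $\Gamma$, $U$, $C_*$ and on test functions. Positive exponents denoted by $c$ or $C$ depend only on $\Gamma$, and may change from line to line. Since $U$ and $C_*$ are arbitrary, we enlarge them slightly without comment. All bounds stated for a fixed $w$ are uniform on compact sets free of elliptic points.

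Choose smooth oriented orthonormal frames on the two discs. Let $n_\gamma(x)\in S^1$ be the direction at $z$ of $\gamma w$, and $\tn_\gamma(x)\in S^1$ the direction at $w$ of $\gamma^{-1}z$. We call
\[
m_\gamma=(n_\gamma,\tn_\gamma)\in\T:=S^1\times S^1\subseteq\R^4
\]
the \emph{mark} of $\gamma$ at $x$. Let $\Pi_m$ be the orthogonal projection of $\R^4$ onto the tangent plane of $\T$ at $m$. The first and second variation formulas for the distance give
\begin{equation}\label{2.1}
\nabla\ell_\gamma=-m_\gamma,\qquad \operatorname{Hess}\ell_\gamma=\Pi_{m_\gamma}+O(1/T)\qquad(\gamma\in\Gamma_T,\ x\in U).
\end{equation}
If $p,p'$ are at distances $\ell,\ell'$ from a point, and subtend there the angle $\phi$, then
\begin{equation}\label{2.2}
\ip p{p'}=\cosh(\ell-\ell')+\sinh\ell\,\sinh\ell'\,(1-\cos\phi).
\end{equation}
Hence $|n_\gamma-n_{\gamma'}|+1/T\asymp\ip{\gamma w}{\gamma'w}^{1/2}/T$ for $\gamma,\gamma'\in\Gamma_T$, and this changes only by a bounded factor as $x$ moves in $U$. The same is true for $\tn$. A unit disc contains $O(1)$ orbit points, so comparing areas gives
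\begin{equation}\label{2.3}
\#\{\gamma\in\Gamma_T:n_\gamma(x)\in I\}\ll|I|\,T\qquad\text{for arcs $I$ with } |I|\ge1/T.
\end{equation}

We need the effective equidistribution of $\Gamma$ in Cartan coordinates \cite{Goo,GN}. We recall the standard argument, which shows the uniformity in $x$.

\begin{lemma}\label{L2.1}
There is $c_0\in(0,1)$ such that, for $x\in U$, arcs $I,I'$, and intervals $I''$ contained in a fixed compact set, the number of $\gamma\in\Gamma$ with $m_\gamma(x)\in I\times I'$ and $\ell_\gamma(x)-\log T\in I''$ is
\[
\frac{|I|\,|I'|}{4\pi^2}\,T\int_{I''}\varrho+O(T^{1-c_0}).
\]
\end{lemma}

\begin{proof}
We are counting the elements of $g^{-1}\Gamma g'$ in a box $B$ in Cartan coordinates, with $g,g'$ in a compact set. Multiplication on either side by an element within $r$ of the identity changes these coordinates by $O(r)$. The count therefore lies between the integrals, over $B$ shrunk and enlarged by $O(r)$, of a matrix coefficient of two smooth bumps on $\Gamma\backslash\mathrm{PSL}_2(\R)$ of radius $r$ and integral one. By exponential mixing, this coefficient is the reciprocal of the covolume up to $O(r^{-C}T^{-c})$. Take for $r$ a small negative power of $T$.
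\end{proof}

If $\Gamma$ has cusps, fix a $\Gamma$-invariant family of disjoint horodiscs, one at each parabolic fixed point, which miss the two discs defining $U$. The next two lemmas control their effect.

\begin{lemma}\label{L2.2}
Let $y,y'\in\H$ and $D\ge0$. For all but $O(e^D)$ of the $\gamma\in\Gamma$ with $d(y,\gamma y')\le D$, the points $y$ and $\gamma y'$ lie in the same horodisc.
\end{lemma}

\begin{proof}
If $y'$ lies in no horodisc, then it belongs to a fixed compact set modulo $\Gamma$, and we compare areas. Otherwise let $y'$ lie at depth $r'$ in its horodisc. Consider a horodisc which does not contain $y$ and is at distance $r$ from it. In the upper half plane we may take it to be $\{\operatorname{Im}>1\}$, with $y=ie^{-r}$. The points $\gamma y'$ in it have imaginary part $e^{r'}$, and their real parts are spaced $\asymp1$ apart. The number within distance $D$ of $y$ is thus $O(e^{(D+r'-r)/2})$, and it is zero unless $r\le D-r'$. By area, $O(e^r)$ horodiscs come within distance $r+1$ of $y$. Summing over unit ranges of $r\le D-r'$ gives $O(e^D)$.
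\end{proof}

\begin{lemma}\label{L2.3}
Let $x\in U$, $m\in\T$, $s\in\R$, $T^{-1/2}\le h\le1$ and $L\ge1$. There are $O(Th^2+\sqrt L)$ elements $\gamma\in\Gamma_T$ with $|m_\gamma(x)-m|\ll h$ and $|\ell_\gamma(x)-s|\le L/T$.
\end{lemma}

\begin{proof}
Let $y,y'$ be at distance $\log(1/h)$ from $z,w$, in the two directions given by $m$. By \eqref{2.2}, the segment from $z$ to $\gamma w$ passes within $O(1)$ of $y$ and of $\gamma y'$. Hence $d(y,\gamma y')\le\log(Th^2)+O(1)$. By Lemma \ref{L2.2}, all but $O(Th^2)$ of our elements lie in one coset $\{\beta^j\gamma_0\}$ of the stabilizer of a horodisc. Since $z$ and $\gamma_0w$ lie outside that horodisc, $\ip z{\beta^j\gamma_0w}$ is a quadratic polynomial in $j$ with leading coefficient $\gg1$. It lies in a given interval of length $O(L)$ for $O(\sqrt L)$ integers $j$.
\end{proof}

As in \cite{BPZ,KK}, we count pairs $(\gamma,\gamma')$ by grouping them according to $\gamma^{-1}\gamma'$.

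\begin{lemma}\label{L2.4}
Fix $w$, and let $L\ge1$ and $1/T\le h\ll1$. The number of $(\gamma,\gamma')\in\Gamma_T^2$ with
\[
\gamma w\ne\gamma'w,\qquad|\ell_\gamma-\ell_{\gamma'}|\le L/T,\qquad|n_\gamma-n_{\gamma'}|\le h
\]
has integral $O(LTh)$ as $z$ runs over its disc. If $h\ge T^{-1/2}$ and we also require $|\tn_\gamma-\tn_{\gamma'}|\le h$, then the integral is $O(LTh^2\log^2T)$.
\end{lemma}

\begin{proof}
Put $\beta=\gamma^{-1}\gamma'$, $y=\gamma^{-1}z$ and $D=d(w,\beta w)\gg1$. The translates of the disc have bounded overlap. Hence the contribution of $\beta$ is at most a constant times the area of
\[
\{y\in\H:\ \ip yw\asymp\ip y{\beta w}\asymp T,\ \ |\ip y{w-\beta w}|\ll L\}.
\]
Choose coordinates in which $w$ and $\beta w$ are $(\cosh\frac D2,\pm\sinh\frac D2,0)$. On this set we have $y_0\asymp T/\cosh\frac D2$, $|y_2|\le y_0$ and $|y_1|\ll Le^{-D/2}$. The area element is $dy_1dy_2/y_0$, so the area is $O(Le^{-D/2})$. By \eqref{2.2} we have $e^D\ll T^2h^2$. Since $O(Y)$ elements $\beta$ have $e^D\asymp Y$, summing over dyadic $Y$ gives the first bound.

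For the second bound, apply \eqref{2.2} at the vertices $w$ and $\beta w$ of the triangle $w,\beta w,y$. It shows that $\tn_\gamma$ and $\tn_{\gamma'}$ are within $O(Y^{-1/2})$ of the directions at $w$ of $\beta w$ and $\beta^{-1}w$, respectively. These two directions are therefore within $O(h')$ of each other, where $h'=\min(1,h+Y^{-1/2})$. As in Lemma \ref{L2.3}, it follows that $d(y',\beta y')\le\log(Yh'^2)+O(1)$ for one of $O(1/h')$ fixed points $y'$ at distance $\log(1/h')$ from $w$. By Lemma \ref{L2.2}, there are $O(Yh')$ such $\beta$ which are not parabolic.

A horodisc at distance $r$ from $w$ is preserved by $O(\sqrt Ye^{-r})$ nontrivial elements with $e^D\ll Y$. Thus there are $O(\sqrt Y\log T)$ parabolic $\beta$ to consider. Summing $LY^{-1/2}(Yh+\sqrt Y\log T)$ over dyadic $Y\ll T^2h^2$ gives the claim.
\end{proof}

\section{Bisectors and the pair correlation}\label{sec3}

In this section $w$ is fixed, $z_0=(1,0,0)$, and $P=\Gamma_Tw\subseteq\R^3$. The points of $P$ have Euclidean norm $\asymp T$, and $\#P\ll T$. By \eqref{2.3}, a Euclidean ball of radius $r\ge1$ contains $O(r)$ of them. A pair of points is \emph{$\sigma$-separated} if it subtends an angle at least $\sigma$ at $z_0$.

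\begin{lemma}\label{L3.1}
Let $1/T\le\eps\le1$ and $0<\kappa<1$. There are $O(\kappa^{-4}\eps T^4\log T)$ quadruples in $P^4$ with
\[
\ip{q_1}{q_1'},\ \ip{q_2}{q_2'}\gg\kappa^2T^2,\qquad|\ip{q_1}{q_1'}-\ip{q_2}{q_2'}|\le\eps T^2.
\]
\end{lemma}

\begin{proof}
We may assume that $\eps\le\kappa^4$. Let $\phi_q$ be the polar angle of $q$, and put $a_q=\log\sinh d(z_0,q)$. By \eqref{2.2}, each of the two pairs subtends an angle $\gg\kappa$, and satisfies
\[
\log\ip q{q'}=a_q+a_{q'}+\log\big(1-\cos(\phi_q-\phi_{q'})\big)+O(\kappa^{-2}T^{-2}).
\]
Let $\omega\ge0$ be a smooth cutoff at scale $\kappa$, which vanishes near $0$ and equals $1$ at these angles. By Fej\'er's kernel, the number of quadruples is $\ll\eps\kappa^{-2}\int_{|t|\le\kappa^2/\eps}|S(t)|^2dt$, where
\[
S(t)=\sum_{q,q'\in P}e^{it(a_q+a_{q'})}k_t(\phi_q-\phi_{q'}),\qquad k_t(\phi)=\omega(\phi)(1-\cos\phi)^{it}.
\]
The second derivative of $\log(1-\cos\phi)$ is at most $-\frac12$. Van der Corput's lemma thus gives $\widehat k_t(j)\ll(1+|t|)^{-1/2}$. Let $N_0\ll T$ be a large multiple of $(1+|t|)/\kappa$. For $|j|>N_0$ the phase is not stationary, and $\widehat k_t(j)\ll(\kappa j)^{-2}$. The large sieve and \eqref{2.3} give
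\[
\sum_{|j|\le N}\Big|\sum_{q\in P}e^{ita_q}e^{ij\phi_q}\Big|^2\ll(N+T)T.
\]
Hence $S(t)\ll(1+|t|)^{-1/2}T^2$, and the lemma follows.
\end{proof}

We also need a crude bound. There is $c_1\in(0,1)$ such that, for every Euclidean unit vector $a$ and every $\delta\ge1/T$,
\begin{equation}\label{3.1}
\#\{(p,p')\in P^2:|\ip a{p-p'}|\ll\delta T\}\ll\delta^{c_1}T^2.
\end{equation}
Indeed, $p/T=\frac12e^r(1,n)+O(T^{-2})$ with $r$ bounded and $n\in S^1$. The $n$ with $|\ip a{(1,n)}|\le\delta^{2/3}$ have measure $O(\delta^{1/3})$. For any other $n$, the condition that $\ip ap/T$ lie in a given interval of length $O(\delta)$ confines $r$ to an interval of length $O(\delta^{1/3})$. Now apply Lemma \ref{L2.1} to squares of side $\delta$ in the variables $(n,r)$, after increasing $\delta$ to $T^{-c_0/2}$ if it is smaller.

The bisector of $p$ and $p'$ is determined by the line $\R(p-p')$. Let $\EE(\eps)$ be the number of ways to choose two $\sigma$-separated ordered pairs in $P$ whose lines make an angle at most $\eps$.

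\begin{lemma}\label{L3.2}
For $1/T\le\eps\le1$ and $0<\sigma<1$ we have $\EE(\eps)\ll(\sigma^{-1}\log T)^C\eps^{1+c}T^4$.
\end{lemma}

\begin{proof}
Divide the projective plane into cells of side $\asymp\eps$. Let $N(B)$ be the number of $\sigma$-separated pairs whose line lies in the cell $B$. Then $\EE(\eps)\ll\sum N(B)^2$, and $\sum N(B)\ll T^2$.

A unit vector $V$ along $p-p'$ has $|\ip VV|\gg\sigma^2$ by \eqref{2.2}, and the reflection
\[
Y\longmapsto Y-2\frac{\ip YV}{\ip VV}V
\]
exchanges $p$ and $p'$. For each occupied cell choose one such vector $V_B$, with reflection $s_B$. Every pair $(p,q)$ counted by $N(B)$ satisfies
\begin{equation}\label{3.2}
q=s_Bp+O(\sigma^{-4}\eps T),\qquad p=s_Bq+O(\sigma^{-4}\eps T).
\end{equation}
So each point has $O(\sigma^{-4}\eps T)$ partners in $B$, and $\EE(\eps)\ll\sigma^{-4}\eps T^4$.

Put $K=\eps^{-c}$, with $c$ small in terms of $c_1$. By the bound just proved, we may assume that $K\ge\sigma^{-4}\log T$. Call $B$ \emph{rich} if $N(B)\ge\eps T^2/K$, and let $H$ be the number of rich cells. The other cells contribute $O(\eps T^4/K)$. Since $N(B)\ll K\eps T^2$, so do the rich cells if $H\le\eps^{-1}K^{-3}$. We assume that $H>\eps^{-1}K^{-3}$ and derive a contradiction.

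By \eqref{3.1}, for $\delta\ge\eps$,
\begin{equation}\label{3.3}
\#\{\text{rich cells within $\delta$ of a given projective line}\}\ll\delta^{c_1}K/\eps\le\delta^{c_1}K^4H.
\end{equation}
For rich $B$, let $P_B$ be the set of $p$ with at least $N(B)/(2\#P)$ partners in $B$. Then $\#P_B\gg T/K^2$. Two applications of Cauchy's inequality give $\gg H^2T^2K^{-8}$ choices of rich cells $B_1,B_2$ and points $p,p'\in P_{B_1}\cap P_{B_2}$. Put $\kappa=K^{-13/c_1}$. By \eqref{2.3} and \eqref{3.3}, this lower bound persists if we require that $B_1,B_2$ be at least $\kappa$ apart and that $(p,p')$ be $\kappa$-separated. Now choose partners $q_i$ of $p$ and $q_i'$ of $p'$ in $B_i$, for $i=1,2$. We obtain
\begin{equation}\label{3.4}
\gg H^2T^2K^{-8}(\eps T/K)^4\ge K^{-18}\eps^2T^6
\end{equation}
distinct sextuples $(p,p',q_1,q_1',q_2,q_2')$.

We count them again, starting from the last four points. By \eqref{3.2},
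\[
\ip{q_i}{q_i'}=\ip p{p'}+O(K^C\eps T^2)\gg\kappa^2T^2.
\]
Lemma \ref{L3.1} therefore leaves $O(K^C\eps T^4)$ choices for these four points. Fix one.

The map $g=s_{B_2}s_{B_1}$ sends $q_1,q_1'$ to $q_2,q_2'$, up to $O(K^C\eps T)$. It has determinant one, so it preserves the Lorentzian cross product. The vectors $q_1/T$, $q_1'/T$ and their cross product have determinant $\gg\kappa^4$ in absolute value. Hence $g$ is determined up to $O(K^C\eps)$. The image of $g-I=s_{B_2}(s_{B_1}-s_{B_2})$ is the plane spanned by $V_{B_1}$ and $V_{B_2}$. As these vectors make an angle $\gg\kappa$, we have $V_{B_1}=(g-I)Y$ for some $Y$ with $|Y|\ll K^C$. It follows that all possible cells $B_1$ lie within $O(K^C\eps)$ of one projective line. By \eqref{3.3} there are $O(K^C\eps^{c_1-1})$ of them. Given $B_1$, there are $O((K\eps T)^2)$ choices of $p,p'$.

The number of sextuples is thus $O(K^C\eps^{2+c_1}T^6)$, with $C$ independent of $c$. For $c$ small and $T$ large, this contradicts \eqref{3.4}.
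\end{proof}

Let $\Omega$ be a compact subset of the open forward cone $\{az:a>0,\ z\in\H\}$. Fix $g\in C_c^\infty(0,\infty)$ and $f\in C_c^\infty(\R)$, and write $f_L(y)=L^{-1}f(y/L)$. For $\PP\subseteq P^2$ and $Z\in\Omega$ put
\[
S_L(\PP,Z)=\frac1T\sum_{(p,p')\in\PP}g\big(\ip Zp/T\big)f_L\big(\ip Z{p'-p}\big).
\]

\begin{proposition}\label{P3.3}
If all pairs in $\PP$ are $\sigma$-separated and $1\le M\le L\le T$, then
\[
\int_\Omega|S_M(\PP,Z)-S_L(\PP,Z)|^2dZ\ll(\sigma^{-1}\log T)^C(L/T)^c.
\]
\end{proposition}

\begin{proof}
We have $(f_M-f_L)(Ty)=T^{-1}\int b(\alpha)e^{2\pi i\alpha y}d\alpha$, where
\[
b(\alpha)=\widehat f(M\alpha/T)-\widehat f(L\alpha/T)\ll\min\big(L|\alpha|/T,\ 1,\ T^2/\alpha^2\big).
\]
Attach to each pair the vector $V=(p'-p)/T$, so that $\sigma\ll|V|\ll1$. Insert a smooth majorant of $\Omega$, expand the square, and integrate by parts in $Z$. Two pairs whose lines make the angle $\vartheta$ contribute
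\[
\ll T^{-4}\iint\frac{|b(\alpha)b(\alpha')|\,d\alpha\,d\alpha'}{(1+|\alpha V-\alpha'V'|)^{10}}
\ll\sigma^{-1}T^{-4}\int\frac{|b(\alpha)|\,d\alpha}{(1+\sigma|\alpha|\vartheta)^{8}}.
\]
We sum this using Lemma \ref{L3.2} in dyadic ranges of $\vartheta$. The result is
\[
\ll(\sigma^{-1}\log T)^C\int|b(\alpha)|\big((1+|\alpha|)^{-1-c}+T^{-1-c}\big)d\alpha
\ll(\sigma^{-1}\log T)^C(L/T)^c.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{Thm1} {\em (i)}]
Take $C_*$ large in terms of $g$ and $\Omega$. Let $\PP$ consist of all pairs with $p\ne p'$, and let $L=T^{1-c_0/2}$. Lemma \ref{L2.1} and partial summation give
\[
S_L(\PP,az)=I(az)+O(T^{-c}),\qquad I(az):=\Big(\frac{2\pi}{ae_wV_\Gamma}\Big)^2\int g\int f.
\]
By Lemma \ref{L2.4}, the pairs which are not $\sigma$-separated contribute $O(\sigma)$ in $L^1(\Omega)$, both to $S_1$ and to $S_L$. Apply Proposition \ref{P3.3} to the other pairs, with $\sigma$ a small negative power of $T$. We obtain
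\begin{equation}\label{3.5}
|S_1(\PP,Z)-I(Z)|\le T^{-c}\quad\text{outside a set of measure }O(T^{-c}).
\end{equation}
The function $S_1-I$ has Lipschitz constant $O(T^4)$. So the set where its absolute value exceeds $2T^{-c}$ is covered by $O(T^{15-c})$ balls of radius $T^{-5}$. Letting $T$ run over the powers of $2$, we find that $S_1\to I$ outside a set of Hausdorff dimension at most $3-c/5$.

Apply this to a countable dense family of test functions, and to countably many $\Omega$. If $az$ avoids all the exceptional sets, then the measures
\begin{equation}\label{3.6}
\frac1T\sum_{j_1\ne j_2}\delta_{(\lambda_{j_1}/T,\ \lambda_{j_2}-\lambda_{j_1})},\qquad T=2,4,8,\ldots,
\end{equation}
converge vaguely to Lebesgue measure on $(0,\infty)\times\R$. For $f\ge0$ in $C_c(\R)$, the sum of $f(\lambda_{j_2}-\lambda_{j_1})$ over $T<\lambda_{j_1}\le uT$ is then $(u-1)T\int f+o(T)$, uniformly in $u\in[1,2]$. Adding the dyadic ranges gives $R_2(f,X)\to\int f$. If this fails at $z$, the whole ray through $z$ is exceptional. Such $z$ therefore form a set of dimension at most $2-c/5$.
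\end{proof}

From now on the two discs defining $U$ contain no elliptic points. A \emph{square} in $\T$ is a product of two arcs of equal length.

\begin{corollary}\label{C3.4}
Let $r_1=T^{-c_2}$, with $c_2>0$ small enough, and let $2\le M\le1/r_1$. For $x\in U$ outside a set of measure $O(r_1)$, and for any two squares $B,B'\subseteq\T$ of side $r_1$, there are $O(MTr_1^4)$ pairs $(\gamma,\gamma')\in\Gamma_T^2$ with
\[
m_\gamma(x)\in B,\quad m_{\gamma'}(x)\in B',\quad|n_\gamma(x)-n_{\gamma'}(x)|\ge1/M,\quad|\ell_\gamma(x)-\ell_{\gamma'}(x)|\le M/T.
\]
\end{corollary}

\begin{proof}
Fix $w$, and take $\sigma$ to be a small multiple of $1/M$. Split the $\sigma$-separated pairs into $O(r_1^{-4})$ classes $\PP$, according to the squares of side $r_1$ which contain their marks at $(z_0,w)$. By the remark after \eqref{2.2}, the pairs in the statement belong to $O(1)$ classes. For suitable fixed $f,g\ge0$, those in $\PP$ number at most $MT\,S_M(\PP,az)$, for each $a\in[1,2]$.

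Take $L=T^{1-c_0/3}$. Lemma \ref{L2.1} gives $S_L(\PP,az)\ll r_1^4$. By Proposition \ref{P3.3} and Chebyshev's inequality, the stated bound holds for all classes, outside a set of $z$ of measure
\[
\ll r_1^{-12}(M\log T)^C(L/T)^c.
\]
This is $O(r_1)$ when $c_2$ is small.
\end{proof}

\section{Moments of the number of lattice points in thin annuli}\label{sec4}

For $L\ge1$ and $(x,s)\in U\times\R$, let
\[
X_L(x,s)=\#\{\gamma\in\Gamma_T:|\ell_\gamma(x)-s|\le L/T\}.
\]
Norms are taken over $U\times\R$. Expanding the square and using Lemma \ref{L2.4}, we get
\begin{equation}\label{4.1}
\|X_L\|_2\ll L.
\end{equation}
For $\chi\in C_c^\infty(\R)$, let $\chi_L(y)=L^{-1}\chi(y/L)$ and $Y_L(x,s)=\sum_{\gamma\in\Gamma_T}\chi_L(T(\ell_\gamma(x)-s))$.

\begin{lemma}\label{L4.1}
Let $I$ be a compact interval, with $C_*$ large in terms of $I$ and $U$. For $1\le L\le T^{1/2}$,
\[
\int_U\int_I\Big|Y_L(x,\log T+r)-\varrho(r)\int\chi\Big|^2dr\,dx\ll\frac1L+T^{-c}.
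\]
\end{lemma}

\begin{proof}
For $L'=T^{1-c_0/2}$ in place of $L$, the integrand is $O(T^{-c})$ by Lemma \ref{L2.1}. Moreover,
\[
\int_\R|Y_L-Y_{L'}|^2ds=\frac1T\sum_{\gamma,\gamma'}k\big(T(\ell_\gamma-\ell_{\gamma'})\big),
\]
where $k$ is the autocorrelation of $\chi_L-\chi_{L'}$. It has integral zero, and
\[
k(y)\ll L^{-1}1_{|y|\ll L}+L'^{-1}1_{|y|\ll L'}.
\]
The diagonal contributes $O(1/L)$. The distinct pairs which are not $\sigma$-separated contribute $O(\sigma)$ on average, by Lemma \ref{L2.4}.

For the other pairs, $|\nabla_z(\ell_\gamma-\ell_{\gamma'})|\gg\sigma$. The primitive of $k$ is bounded and supported in $|y|\ll L'$. Insert a smooth cutoff in $z$ and integrate by parts along this gradient. Each pair contributes $O(T^{-2}\sigma^{-2})$ times the measure of the set where $|\ell_\gamma-\ell_{\gamma'}|\ll L'/T$. By Lemma \ref{L2.4} the total is $O(\sigma^{-2}L'/T)$. Take $\sigma=(L'/T)^{1/3}$.
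\end{proof}

We next use the following result of Guth, Wang and Zhang \cite[Theorem 1.1]{GWZ}. Cover the $R^{-1}$-neighbourhood of the cone $\{\xi_1^2+\xi_2^2=\xi_0^2,\ \frac12\le\xi_0\le1\}$ by boundedly overlapping sectors $\theta$ of angular width $R^{-1/2}$. If $\widehat f_\theta$ is supported in $\theta$, then for every $\eps>0$,
\begin{equation}\label{4.2}
\Big\|\sum_\theta f_\theta\Big\|_{L^4(\R^3)}\ll_\eps R^\eps\Big\|\Big(\sum_\theta|f_\theta|^2\Big)^{1/2}\Big\|_{L^4(\R^3)}.
\end{equation}
A smooth partition of unity in $\xi_0$ extends this to any fixed range $|\xi_0|\asymp1$.

\begin{proposition}\label{P4.2}
For $L\ge1$ we have $\|X_L\|_4\ll LT^{o(1)}$.
\end{proposition}

\begin{proof}
By Minkowski's inequality we may take $L=1$. Put $Z=az$ and $W=a'w$, with $a,a'\asymp1$ and $aa'=T/\cosh s$. Then $|\ell_\gamma-s|\le1/T$ implies $\ip Z{\gamma W}=T+O(1)$. It therefore suffices to bound the $L^4$ norm of
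\[
\sum_{\gamma\in\Gamma_T}\chi\big(\ip Z{\gamma W}-T\big)
\]
over the corresponding compact set of $(Z,W)\in\R^6$. Here $\chi\ge0$ is a fixed Schwartz function with compactly supported Fourier transform. Fix a small $\eps>0$, and write
\[
\chi(y)=\chi_0(y)+\sum_{L}L^{-1}\psi_L(y/L),
\]
where $L$ runs over the powers of $2$ in $[1,T^{1-2\eps}]$. The $\psi_L$ are uniformly Schwartz, with frequencies of size $\asymp1$, and $\chi_0\ll T^{2\eps-1}$. The term $\chi_0$ contributes $O(T^{2\eps})$ pointwise.

Fix $L$, and put $R=T^{1-\eps}/L$. Divide $S^1$ into arcs of length $\asymp R^{-1/2}$. For two such arcs let
\[
F_{\theta\theta'}(Z,W)=\frac1L\sum_{\substack{\gamma\in\Gamma_T\\ m_\gamma(x_0)\in\theta\times\theta'}}\psi_L\Big(\frac{\ip Z{\gamma W}-T}L\Big).
\]
Multiply by smooth cutoffs in $Z$ and in $W$. Truncating their Fourier transforms to balls of radius $T^\eps$ causes a negligible error. For fixed $W$, the frequencies in $Z$ of the term indexed by $\gamma$ are then within $O(T^\eps)$ of vectors $\alpha\gamma W/L$ with $|\alpha|\asymp1$. (We identify $\R^3$ with its dual through $\ip\cdot\cdot$.) The vector $\gamma W/T$ has size $\asymp1$, and lies within $O(1/T)$ of the null ray in the direction $n_\gamma(x_0)$. After rescaling by $T/L$, we may thus apply \eqref{4.2} in $Z$ to the sum over $\theta$.

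Since $\ip Z{\gamma W}=\ip{\gamma^{-1}Z}W$, we may likewise apply \eqref{4.2} in $W$ to the functions $\sum_\theta\pm F_{\theta\theta'}$, with arbitrary signs. Averaging over the signs by Khintchine's inequality, we obtain
\[
\Big\|\sum_{\theta,\theta'}F_{\theta\theta'}\Big\|_4^4\ll T^{O(\eps)}\iint\Big(\sum_{\theta,\theta'}|F_{\theta\theta'}|^2\Big)^2dZ\,dW+1,
\]
with the integral taken over the support of the cutoffs.

Up to a negligible error, $F_{\theta\theta'}$ involves only those $\gamma$ with $|\ell_\gamma-s|\le LT^{\eps-1}$. By Lemma \ref{L2.3} with $h=R^{-1/2}$, each $F_{\theta\theta'}$ has $O(LT^\eps)$ such terms. Hence $\sum|F_{\theta\theta'}|^2\ll T^\eps L^{-1}X_{LT^\eps}+1$. Now use \eqref{4.1}, and sum over $L$.
\end{proof}

For a triple $\tau=(\gamma_1,\gamma_2,\gamma_3)\in\Gamma_T^3$, put
\[
\Delta_\tau=(\ell_{\gamma_2}-\ell_{\gamma_1},\ \ell_{\gamma_3}-\ell_{\gamma_1}).
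\]

\begin{corollary}\label{C4.3}
Let $E\subseteq U\times\R$ be measurable, and let $L\ge1$. Consider the triples $\tau$ such that $|\Delta_\tau(x)|\le L/T$, and such that $(x,s)\in E$ whenever $|s-\ell_{\gamma_1}(x)|\le1/T$. The integral over $U$ of their number is $\ll T^{1+o(1)}L^3|E|^{1/4}$.
\end{corollary}

\begin{proof}
The integral is at most $T\int_EX_{2L}^3$. Apply H\"older's inequality and Proposition \ref{P4.2}.
\end{proof}

\section{Non-transversal triples and folds}\label{sec5}

The group $\Gamma$ plays no role in this section. For $t=(m_1,m_2,m_3)\in\T^3$, with $m_i=(n_i,\tn_i)$, let
\[
\sep(t)=\min_{i\ne j}\min\big(|n_i-n_j|,|\tn_i-\tn_j|\big),\qquad N_t=\operatorname{span}(m_2-m_1,m_3-m_1).
\]
Three distinct points of a circle are not collinear. So if $\sep(t)>0$, there are a unique $\Phi_t\in\mathrm{GL}_2(\R)$ and a unique $b_t\in\R^2$ with
\begin{equation}\label{5.1}
\tn_i=\Phi_t(n_i+b_t),\qquad i=1,2,3,
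\end{equation}
and $N_t$ is the graph of $\Phi_t$.

Given a second triple $t'=(m_4,m_5,m_6)$, let $\mathsf B$ be the $4\times4$ matrix with rows $m_2-m_1$, $m_3-m_1$, $m_5-m_4$, $m_6-m_4$. Put $J=\det\mathsf B$. For $v\in\R^4$, let $\DD(v)$ be the derivative of $J$ along the tangent vector $(-\Pi_{m_1}v,\ldots,-\Pi_{m_6}v)$ of $\T^6$. Define
\[
\varsigma(t,t')=\min_{|v|=1}\big(|\mathsf Bv|^2+\DD(v)^2\big)^{1/2}.
\]
The planes $N_t$ and $N_{t'}$ are transversal when $J\ne0$. We call $(t,t')$ a \emph{fold} if $J=0$ and $\varsigma>0$, and \emph{degenerate} if $J=\varsigma=0$.

\begin{lemma}\label{L5.1}
Let $\zeta\in\R^4$ be nonzero. Let $\VV_\zeta$ be the set of $t$ such that $\sep(t)>0$, $\zeta\in N_t$, and $\Phi_t$ is not orthogonal. The degenerate pairs in $\VV_\zeta\times\VV_\zeta$ form a semialgebraic set of dimension at most $7$.
\end{lemma}

\begin{proof}
For $t\in\VV_\zeta$, write $\zeta=(\zeta_1,\zeta_2)=\sum\alpha_im_i$ with $\sum\alpha_i=0$. We have $\zeta_1\ne0$, because $N_t$ is a graph. For $v=(v_1,v_2)\in\R^2\times\R^2$ put
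\[
q_t(v)=-\sum_{i=1}^3\alpha_i\,v\cdot\Pi_{m_i}v=\sum_{i=1}^3\alpha_i\big((n_i\cdot v_1)^2+(\tn_i\cdot v_2)^2\big).
\]
Let $t'\in\VV_\zeta$ with $N_{t'}\ne N_t$. Then $\mathsf B$ has rank three. Its kernel is $N_t^\perp\cap N_{t'}^\perp=\R v$, and the only relation among its rows comes from the two expressions for $\zeta$. By Jacobi's formula for the derivative of a determinant, $\DD(v)$ is a nonzero multiple of $q_t(v)-q_{t'}(v)$. Hence
\begin{equation}\label{5.2}
(t,t')\text{ is degenerate}\iff q_t=q_{t'}\text{ on }N_t^\perp\cap N_{t'}^\perp.
\end{equation}

On $N_t^\perp$ we have $v_1=-\Phi_t^{\mathsf T}v_2$, so \eqref{5.1} gives $\tn_i\cdot v_2=-(n_i+b_t)\cdot v_1$. In the coordinate $v_1$, the restriction of $q_t$ to $N_t^\perp$ is therefore
\[
2\sum_{i=1}^3\alpha_i(n_i\cdot v_1)^2+2(b_t\cdot v_1)(\zeta_1\cdot v_1).
\]
Since $|n_i|=1$ and $\sum\alpha_i=0$, its trace in this coordinate is
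\begin{equation}\label{5.3}
2\,b_t\cdot\zeta_1.
\end{equation}

The planes through $\zeta$ form a projective plane $\mathbb P^2$. The map $t\mapsto(N_t,b_t)$ from $\VV_\zeta$ to $\mathbb P^2\times\R^2$ has finite fibres, because the $n_i$ lie on the two distinct ellipses $|n|=1$ and $|\Phi_t(n+b_t)|=1$. Apart from a set of dimension at most $3$, the set $\VV_\zeta$ is thus a finite union of graphs over open subsets of $\mathbb P^2\times\R^2$.

If the degenerate pairs had dimension $8$, they would contain the product of two such graphs over open boxes. Fix $N_t$ in the first box, and let $b_t$ vary. As $t'$ varies, the line $N_t^\perp\cap N_{t'}^\perp$ takes infinitely many positions in the plane $N_t^\perp$. By \eqref{5.2}, the restriction of $q_t$ to $N_t^\perp$ is then independent of $b_t$. This contradicts \eqref{5.3}.
\end{proof}

\begin{lemma}\label{L5.2}
Consider the tuples $(t_1,\ldots,t_{10},t_1',\ldots,t_{10}')$ of triples with $\sep>0$ for which every pair $(t_i,t_j')$ is degenerate. Delete the third mark from each triple. The resulting subset of $(\T^2)^{20}$ is semialgebraic, of dimension less than $80$.
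\end{lemma}

\begin{proof}
If $\Phi_t$ is orthogonal, then $|n_2-n_1|=|\tn_2-\tn_1|$. This is a nontrivial condition on the first two marks, so we may ignore the tuples containing such a triple.

Let $E,E'\subseteq\bigwedge^2\R^4$ be spanned by the Pl\"ucker vectors of the planes $N_{t_i}$ and $N_{t_j'}$, respectively. The equations $J=0$ say that $E$ and $E'$ are orthogonal for the wedge pairing. By symmetry we may assume that $\dim E\le3$. Recall that a three dimensional subspace on which this pairing vanishes is either $\zeta\wedge\R^4$ for a vector $\zeta$, or the exterior square of a hyperplane.

Suppose that $E=\zeta\wedge\R^4$. Then $E'\subseteq E^\perp=E$, so all twenty triples lie in $\VV_\zeta$. Apply Lemma \ref{L5.1} to the ten pairs $(t_i,t_i')$. The line $\R\zeta$ depends on three parameters, so these tuples have dimension at most $3+70$.

In every other case, the planes with Pl\"ucker vector in $E$ either lie in one hyperplane or form a family of dimension at most one. Their union has dimension at most $3$, and it contains the difference $m_2-m_1$ of each $t_i$. The map $(m_1,m_2)\mapsto m_2-m_1$ is a local diffeomorphism on a dense open semialgebraic subset of $\T^2$. So, given $E$, the first two marks of each $t_i$ lie in a set of dimension at most $3$. The subspace $E$ depends on at most nine parameters, and the total dimension is at most $9+30+40=79$.
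\end{proof}

\begin{proposition}\label{P5.3}
Let $M\ge2$ and $0<r,\delta<1$. Let $\nu$ be a measure on $\{t\in\T^3:\sep(t)\ge1/M\}$ such that $\nu(B\times B'\times\T)\ll M^{51}r^4$ for all squares $B,B'$ of side $r$. Then
\[
(\nu\otimes\nu)\{|J|+\varsigma\le2\delta\}\ll M^C(\delta+r)^c.
\]
\end{proposition}

\begin{proof}
A semialgebraic set has the same dimension as its Zariski closure \cite[Section 2.8]{BCR}. So there is a nonzero trigonometric polynomial $G$ on $(\T^2)^{20}$ which vanishes on the set in Lemma \ref{L5.2}. On the compact set $(\T^3)^{20}$, the continuous semialgebraic function $|G|\prod_i\sep(t_i)\sep(t_i')$ vanishes wherever $\sum_{i,j}(|J|+\varsigma)(t_i,t_j')$ does. By \L ojasiewicz's inequality \cite[Corollary 2.6.7]{BCR}, a fixed power of the first function is bounded by a multiple of the second. Consequently, if all one hundred pairs have $|J|+\varsigma\le2\delta$, and all the triples have $\sep\ge1/M$, then $|G|\ll M^{20}\delta^c$.

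The set $\{|G|\le\eta\}$ has volume $O(\eta^c)$. Covering it by products of squares of side $r$, we see that these tuples have $\nu^{\otimes20}$-measure $O(M^C(\delta+r)^c)$. On the other hand, by two applications of H\"older's inequality their measure is at least
\[
\nu(\T^3)^{-180}\,(\nu\otimes\nu)\{|J|+\varsigma\le2\delta\}^{100}.
\]
Since $\nu(\T^3)\ll M^{51}$, the proposition follows.
\end{proof}

\section{The case where $J$ is small}\label{sec6}

For $\tau,\tau'\in\Gamma_T^3$, let $\Psi=(\Delta_\tau,\Delta_{\tau'}):U\to\R^4$. We regard $\sep$, $\mathsf B$, $J$, $\DD$ and $\varsigma$ as functions of $x$, through the marks at $x$. Rotating the frames does not change $J$, so \eqref{2.1} gives
\begin{equation}\label{6.1}
d\Psi=-\mathsf B,\qquad dJ=\DD+O(1/T).
\end{equation}

Put $h_0=T^{-1/4-1/400}$. For $h_0\le h\le1$ let
\[
a_h=\max(1,Th^4),\qquad\rho_h=\frac{a_h}{Th^4}\in[1,T^{1/100}].
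\]
Fix a large constant $C_0$, and let $\Lambda\ge2$. We say that $\gamma$ is \emph{$h$-regular at $x$} if at most $\Lambda a_h$ elements $\gamma'\in\Gamma_T$ satisfy
\begin{equation}\label{6.2}
|m_{\gamma'}(x)-m_\gamma(x)|\le C_0h,\qquad|\ell_{\gamma'}(x)-\ell_\gamma(x)|\le C_0\rho_hh^2.
\end{equation}
The second part of Lemma \ref{L2.4}, with $L=C_0T\rho_hh^2$, shows that
\begin{equation}\label{6.3}
\int_U\#\{\gamma\in\Gamma_T:\gamma\text{ is not $h$-regular at }x\}\,dx\ll T\Lambda^{-1}\log^2T.
\end{equation}

\begin{lemma}\label{L6.1}
Let $0<\delta<1$ be small, and let $h_0\le h\le\delta^5$. Let $\GG$ be the set of $(\tau,\tau')\in\Gamma_T^6$ for which there is a point $x_1\in U$ where all six elements are $h$-regular and
\[
|\Psi|\le h^2,\qquad|J|\le h,\qquad\varsigma\ge\delta.
\]
Then $\#\GG\ll\delta^{-4}\Lambda^6T^6h^2$.
\end{lemma}

\begin{proof}
Cover $U$ by $O(h^{-4})$ balls of radius $h$. Fix one of them, $Q$, with centre $x_Q$, and let $\GG_Q$ consist of the sextuples with $x_1\in Q$. We must show that $\#\GG_Q\ll\delta^{-4}\Lambda^6T^6h^6$.

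Every plane in $\R^4$ contains a unit vector on which $\DD$ vanishes. So the three largest singular values of $\mathsf B(x_1)$ are at least $\delta$, and some unit vector $v$ has $|\mathsf Bv|\le h\delta^{-3}$. This has two consequences. First, $|\Psi|\ll h^2$ on the box about $x_1$ with side $\delta^3h$ in the direction $v$ and sides $h^2$ in the other directions. This box has measure $\gg\delta^3h^7$, and lies in $3Q$. Second, $|\DD(v)|\ge\delta/2$. So the gradient of $J$ on $\T^6$ has size $\gg\delta$ at the marks in question.

Divide $\T$ into squares $B$ of side $\asymp h$. Let $\CC$ be the set of sextuples of squares which contain the marks at $x_Q$ of some member of $\GG_Q$. On their union we have $|J|\ll h$ and $|\nabla J|\gg\delta$. Since $J$ is a fixed trigonometric polynomial, this union has volume $O(h/\delta)$. Thus
\begin{equation}\label{6.4}
\#\CC\ll\delta^{-1}h^{-11}.
\end{equation}

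For each square $B$, let $f_B(s)$ be the number of $\gamma\in\Gamma_T$ which are $h$-regular at some point of $Q$ and satisfy
\[
m_\gamma(x_Q)\in B,\qquad|\ell_\gamma(x_Q)-s|\le C_1h^2,
\]
where $C_1$ is a large constant. Let $y$ be normal coordinates at $x_Q$, let $m_B$ be the centre of $B$, and put $F_B(y,s)=f_B(s+m_B\cdot y)$. When $m_\gamma(x_Q)\in B$, we have $\ell_\gamma=\ell_\gamma(x_Q)-m_B\cdot y+O(h^2)$ on $3Q$. Hence, for a suitable interval $I$ of bounded length,
\begin{equation}\label{6.5}
\delta^3h^{11}\,\#\GG_Q\ll\int_{3Q}\int_I\int_I\ \sum_{(B_1,\ldots,B_6)\in\CC}\ \prod_{i=1}^3F_{B_i}(y,s)\prod_{i=4}^6F_{B_i}(y,s')\,ds\,ds'dy.
\end{equation}

Suppose that two elements have marks at $x_Q$ in the same square, and values $\ell_\gamma(x_Q)$ within $\rho_hh^2$ of each other. They then satisfy \eqref{6.2} throughout $Q$. So any interval of length $\rho_hh^2$ contains at most $\Lambda a_h$ of the values that enter $f_B$.

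Write $f_B=f_B^\flat+f_B^\sharp$, where $f_B^\flat$ is the convolution of $f_B$ with a Schwartz kernel of width $\rho_hh^2$, whose Fourier transform equals $1$ for $|\alpha|\le(\rho_hh^2)^{-1}$. Then
\begin{equation}\label{6.6}
|f_B^\flat|\ll\Lambda a_h/\rho_h=\Lambda Th^4,\qquad|f_B^\sharp|+\|f_B^\sharp\|_{L^2(\R)}\ll\Lambda a_h.
\end{equation}
Split $F_B=F_B^\flat+F_B^\sharp$ accordingly. Let $\varphi$ be a Schwartz function on $\R^4$ with compactly supported Fourier transform, such that $\varphi(y/h)\ge1$ on $3Q$. The Fourier transform of $\varphi(y/h)F_B^\sharp(y,s)$ is supported where
\[
|\xi-\alpha m_B|\ll h^{-1},\qquad|\alpha|\ge(\rho_hh^2)^{-1}.
\]
Two such sets meet only if $|m_B-m_{B'}|\ll\rho_hh$. By Plancherel's theorem, any family $\mathcal A$ of squares therefore satisfies
\begin{equation}\label{6.7}
\int_{3Q}\int_\R\Big|\sum_{B\in\mathcal A}F_B^\sharp\Big|^2ds\,dy\ll h^4\rho_h^2(\Lambda a_h)^2\,\#\mathcal A.
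\end{equation}

Expand the product in \eqref{6.5}. By \eqref{6.4} and \eqref{6.6}, the term with six factors $F^\flat$ is
\[
\ll h^4(\Lambda Th^4)^6\delta^{-1}h^{-11}=\delta^{-1}\Lambda^6T^6h^{17}.
\]
In any other term, pick a factor $F^\sharp$ and sum over its square first. Bound the other five factors by $O(\Lambda a_h)$. Then apply \eqref{6.7}, followed by Cauchy's inequality over the $O(h^{-10})$ choices of the other five squares. This gives
\[
\ll h^4\rho_h(\Lambda a_h)^6h^{-5}(\#\CC)^{1/2}\ll\delta^{-1}\Lambda^6T^6h^{17}\cdot\rho_h^7h^{1/2}.
\]
Finally $\rho_h^7h^{1/2}\le1$, because $\rho_h>1$ only when $h<T^{-1/4}$. The required bound for $\#\GG_Q$ follows.
\end{proof}

Let $\TT_M(x)$ be the set of $\tau\in\Gamma_T^3$ with $|\Delta_\tau(x)|\le M/T$ and $\sep\ge1/M$ at $x$.

\begin{proposition}\label{P6.2}
There are constants $A>1$ and $\kappa_0>0$ with the following property. Let $M=T^\kappa$, with $\kappa\in(0,\kappa_0]$ fixed. For all $x\in U$ outside a set of measure $O(1/M)$, we have $\#\TT_M(x)\le TM^5$ and
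\[
\#\{(\tau,\tau')\in\TT_M(x)^2:|J(x)|\le M^{-A}\}\ll T^2/M.
\]
\end{proposition}

\begin{proof}
Corollary \ref{C4.3} gives $\int_U\#\TT_M\ll TM^4$, and the first assertion follows.

Take $\Lambda=M^{50}$. Discard $\tau\in\TT_M(x)$ if $X_M(x,\ell_{\gamma_1}(x))>\Lambda$. Also discard it if one of its elements fails to be $h$-regular at $x$, for some $h=2^jh_0\le1$ with $j\ge0$. By \eqref{4.1} and \eqref{6.3}, Corollary \ref{C4.3} applies to the discarded triples with
\[
|E|\ll M^2\Lambda^{-2}+M\Lambda^{-1}\log^3T.
\]
Their number thus has integral $O(TM^{-9})$. Outside a set of measure $O(1/M)$, they enter at most $2T^2M^{-3}$ pairs $(\tau,\tau')$. From now on we consider only the remaining triples.

\noindent{\bf Case I:} $\varsigma$ is small. Let $\nu_x$ be the measure on $\T^3$ which puts mass $1/T$ at the marks of each remaining triple. A pair $(\gamma_1,\gamma_2)$ begins at most $\Lambda$ of these triples. By Corollary \ref{C3.4}, for $x$ outside a set of measure $O(1/M)$, the measure $\nu_x$ satisfies the hypothesis of Proposition \ref{P5.3} with $r=T^{-c_2}$. Put $\delta=M^{-A_1}$, where $A_1$ is a large constant, and then take $\kappa_0$ small. We find $O(T^2/M)$ pairs with $|J|+\varsigma\le2\delta$.

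\noindent{\bf Case II:} $\varsigma\ge\delta$. Let $\eps$ run over the numbers $2^jT^{-1/2}\le2M^{-A}$ with $j\ge0$. Given $(\tau,\tau')$, let $E_\eps$ be the set of $x$ at which both triples remain, $\varsigma\ge\delta$, and $\eps/2<|J|\le\eps$. For $\eps=T^{-1/2}$ we omit the lower bound on $|J|$. We claim that
\begin{equation}\label{6.8}
|E_\eps|\ll\delta^{-4}M^4T^{-4}\eps^{-1}.
\end{equation}

The level sets of the five components of $(\Psi,J)$ are semialgebraic, of bounded complexity. Any four components therefore take prescribed values at $O(1)$ points where their Jacobian is nonzero. If $\eps>T^{-1/2}$, the area formula for $\Psi$ now gives \eqref{6.8}.

If $\eps=T^{-1/2}$, then by \eqref{6.1} the differential of $(\Psi,J)$ has a maximal minor of size $\gg\delta^4$ at each point of $E_\eps$. This minor involves $dJ$, because $|J|\le T^{-1/2}$. Apply the area formula to $J$ and three components of $\Psi$. It gives $|E_\eps|\ll\delta^{-4}(M/T)^3T^{-1/2}$, which proves \eqref{6.8}.

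Choose $h=2^jh_0\ge\eps$ with $j\ge0$ minimal. For $A$ large and $\kappa_0$ small, we have $M/T\le h^2$ and $h\le\delta^5$. By Lemma \ref{L6.1}, the set $E_\eps$ is nonempty for $O(\delta^{-4}\Lambda^6T^6h^2)$ pairs. Hence
\[
\sum_{\tau,\tau'}|E_\eps|\ll\delta^{-8}\Lambda^6M^4T^2\,\frac{h^2}\eps\ll\delta^{-8}\Lambda^6M^4T^2\max\big(\eps,T^{-1/200}\big).
\]
If $A$ is large in terms of $A_1$, and $\kappa_0$ is then small enough, the sum over $\eps$ is $O(T^2/M^2)$. Markov's inequality completes the proof.
\end{proof}

\section{The transversal case and the triple correlation}\label{sec7}

\begin{lemma}\label{L7.1}
Let $T^{-c_0/7}\le\eps\le\eta\ll1$ and $1\le L\le T^{1/2}$. Then
\[
\int_U\#\{(\tau,\tau')\in\Gamma_T^6:|\Psi(x)|\le L/T,\ \eps\le|J(x)|\le\eta\}\,dx\ll T^2L^4\eta^c.
\]
\end{lemma}

\begin{proof}
Let $r$ be a small constant multiple of $\eps^2$. The first two derivatives of $\Psi$ are bounded. By the inverse function theorem, each point counted for $(\tau,\tau')$ lies in a component of $\{|\Psi|<r\}$ which $\Psi$ maps diffeomorphically onto the ball of radius $r$, and on which $J$ varies by a factor of at most $2$. The points with $|\Psi|\le L/T$ fill a proportion $O((L/(Tr))^4)$ of such a component. So the integral is
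\[
\ll\Big(\frac L{Tr}\Big)^4\int\#\{(\tau,\tau'):|\Psi(x)|\le r,\ |J(x)|\le2\eta\}\,dx,
\]
where we integrate over a neighbourhood of $U$.

By Lemma \ref{L2.1}, a box of side $r$ in the variables $(m,\ell)$ contains $O(Tr^3)$ elements of $\Gamma_T$. The trigonometric polynomial $J$ is not identically zero, as we see by taking $\Phi_t=I$ and $\Phi_{t'}=-I$. So the set $\{|J|\ll\eta\}$ has volume $O(\eta^c)$, and the last integrand is $O(T^6r^4\eta^c)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Thm1} {\em (ii)}]
The pairs $(z,w)$ with an elliptic coordinate form a set of dimension at most two, so we may work in $U$. Fix $g,\chi^1,\chi^2,\chi^3\in C_c^\infty(\R)$, take $C_*$ large, and let
\[
W_L(x)=\int g(s-\log T)\sum_{\substack{\gamma_1,\gamma_2,\gamma_3\in\Gamma_T\\ \mathrm{distinct}}}\ \prod_{i=1}^3\chi^i_L\big(T(\ell_{\gamma_i}(x)-s)\big)\,ds.
\]
With $I=\int g\varrho^3\cdot\prod_i\int\chi^i$, we will show that
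\begin{equation}\label{7.1}
|W_1-I|\le T^{-c}\quad\text{outside a set of measure }O(T^{-c}).
\end{equation}

Let $K$ be a small fixed power of $T$. By \eqref{4.1}, dropping the condition of distinctness changes $W_K$ by $O(1/K)$ in $L^1(U)$. The sum then factors into three functions of the form $Y_K$. Lemma \ref{L4.1}, Proposition \ref{P4.2} and H\"older's inequality give
\begin{equation}\label{7.2}
\|W_K-I\|_{L^1(U)}\ll K^{-1/3}.
\end{equation}

Now put
\[
f(a,b)=\int\chi^1(y)\chi^2(y+a)\chi^3(y+b)\,dy,\qquad F=f-K^{-2}f(\cdot/K).
\]
The function $F$ has integral zero, and is supported in a disc of radius $O(K)$. Its supremum, its Lipschitz constant and its $L^1$ norm are all $O(1)$. By Corollary \ref{C4.3}, the difference $W_1-W_K$ equals
\[
D(x)=\frac1T\sum_\tau g\big(\ell_{\gamma_1}(x)-\log T\big)F\big(T\Delta_\tau(x)\big)
\]
up to $O(1/K)$ in $L^1(U)$. Here $\tau$ runs over the triples of distinct elements of $\Gamma_T$.

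With the exponent $c$ of Lemma \ref{L7.1}, set
\[
\eta=K^{-5/c},\qquad\rho=K^2\eta^{-2},\qquad M=\rho K^{20}.
\]
We take $K$ small enough for Proposition \ref{P6.2} to apply to $M$, and for $M^{-A}/2\ge T^{-c_0/7}$ to hold. Let $\varphi$ be a smooth probability density on the unit ball of $\R^4$. Write $x=\exp_{x_1}(\rho y/T)$, with $x_1$ in a neighbourhood of $U$. For fixed $y$ the map $x_1\mapsto x$ has Jacobian $1+o(1)$. We may therefore estimate $D(x)$ with respect to the measure $dx_1\,\varphi(y)dy$. We remove the $x_1$ which are exceptional in Proposition \ref{P6.2}.

A triple which contributes to $D(x)$ either belongs to $\TT_M(x_1)$ or has $\sep<2/M$ at $x$. By Lemma \ref{L2.4}, and by the same lemma with $z$ and $w$ exchanged, Corollary \ref{C4.3} applies to the second kind with $L\ll K$ and $|E|\ll K^2/M$. These triples thus contribute $O(1/K)$ on average. Up to $O(M^5\rho^2/T)$, the first kind contribute
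\[
D_{x_1}(y)=\frac1T\sum_{\tau\in\TT_M(x_1)}g\big(\ell_{\gamma_1}(x_1)-\log T\big)F\big(T\Delta_\tau(x_1)+\rho\,d\Delta_\tau(x_1)y\big).
\]
We expand $\iint|D_{x_1}(y)|^2\varphi(y)\,dy\,dx_1$ as a sum over $(\tau,\tau')$, and distinguish three ranges of $|J(x_1)|$.

\noindent{\bf Case I:} $|J|\le M^{-A}$. The contribution is $O(1/M)$, by Proposition \ref{P6.2}.

\noindent{\bf Case II:} $M^{-A}<|J|\le\eta$. The integrand vanishes unless $|\Psi(x)|\ll K/T$, and we have $M^{-A}/2\le|J(x)|\le2\eta$. By Lemma \ref{L7.1} in the variable $x$, the contribution is $\ll K^4\eta^c=1/K$.

\noindent{\bf Case III:} $|J|>\eta$. The substitution $u=T\Psi(x_1)-\rho\mathsf By$ turns the integral over $y$ into a bounded multiple of
\[
\frac1{\rho^4|J|}\int(F\otimes F)(u)\,\varphi\Big(\rho^{-1}\mathsf B^{-1}\big(T\Psi(x_1)-u\big)\Big)du.
\]
The second factor of the integrand varies by $O(K/(\rho\eta))$ on the support of the first, which has integral zero. So this expression is $O(K\rho^{-5}\eta^{-2})$. It vanishes unless $|\Psi(x_1)|\ll\rho/T$. By Lemma \ref{L7.1}, the number of such pairs has integral $O(T^2\rho^4)$. The contribution is therefore $\ll K\rho^{-1}\eta^{-2}=1/K$.

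It follows that $|W_1-W_K|\le K^{-1/4}$ outside a set of measure $O(K^{-1/4})$. Together with \eqref{7.2}, this proves \eqref{7.1}.

We conclude as we did after \eqref{3.5}. Since $W_1$ has Lipschitz constant $O(T^4)$, we have $W_1\to I$ along $T=2^j$ outside a set of dimension at most $4-c/5$. This holds simultaneously for any countable family of test functions. When $\chi^1$ is an approximate identity, $f$ approximates $\chi^2\otimes\chi^3$. Hence, outside a set of the same dimension,
\[
\frac1T\sum_\tau\delta_{(\ell_{\gamma_1}-\log T,\ T\Delta_\tau)}\longrightarrow\varrho(r)^3\,dr\,da\,db
\]
vaguely on $\R^3$. A triple with coordinates $(r,a,b)$ corresponds to three terms of the sequence with
\[
\big(\lambda_{j_1}/T,\ \lambda_{j_2}-\lambda_{j_1},\ \lambda_{j_3}-\lambda_{j_1}\big)=\varrho(r)\,(1,a,b)+O(1/T).
\]
This change of variables has Jacobian $\varrho(r)^3$. So the analogue of \eqref{3.6} for triples converges to Lebesgue measure on $(0,\infty)\times\R^2$. Adding the dyadic ranges as before, we find that the triple correlation is Poissonian.
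\end{proof}

\begin{proof}[Proof of Corollary \ref{Cor1}]
Let $N_j$ be the number of $i>j$ with $\lambda_i-\lambda_j\le s$. By Theorem \ref{Thm1}, for almost every $(z,w)$ the averages of $N_j$ and of $\binom{N_j}2$ tend to $s$ and to $s^2/2$, respectively. It remains to note that
\[
N_j-\binom{N_j}2\le1_{N_j\ge1}\le N_j.\qedhere
\]
\end{proof}

\end{document}
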